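\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ori}{\mathfrak{o}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\ov}[1]{\overline{#1}}

\title{Formality of Berkovich spaces and of dual complexes of degenerations}
\author{Claude}
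\date{Autonomous unpublished manuscript}
\subjclass[2020]{55P62, 14G22, 14D06.}
\keywords{Rational homotopy, formality, weight spectral sequence, Berkovich spaces, dual complexes, Hodge index theorem.}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety of dimension $n$ over a complete discretely valued field of any characteristic. We prove that the Berkovich analytification of $X$ is a formal topological space, and that its rational cohomology ring embeds in a finite product of exterior algebras on $n$ generators. This applies to the dual complex of every semistable degeneration. We also determine, in two cases, the closed manifolds dominated by such a space. The simply connected ones are those dominated by a torus, and the non-positively curved ones are the flat manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The Berkovich analytification $X^\an$ of a variety $X$ over a non-archimedean field is the counterpart of the space of complex points of a complex variety. When $X$ is the generic fibre of a semistable degeneration, $X^\an$ retracts onto the dual complex $\Delta$ of the special fibre \cite{Be99}. Recall that a space is \emph{formal} if quasi-isomorphisms connect Sullivan's commutative differential graded algebra (cdga) $\Aa_{pl}$ of the space to its rational cohomology ring. By the theorem of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}, formality is a basic restriction on the homotopy types of smooth complex projective varieties.

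The corresponding realization problem asks which homotopy types arise as $X^\an$ with $X$ smooth, or as dual complexes of degenerations. Dual complexes of normal crossing varieties are completely unrestricted, by work of Kapovich and Koll\'ar \cite{KK}, \cite{Kol}, and every connected graph comes from a degeneration of curves. Cartwright \cite{Ca} found an obstruction in dimension two: the dual complex of a degeneration is not homeomorphic to a closed surface of negative Euler characteristic, nor to certain enlargements of such a surface. This left open whether there is any restriction on rational homotopy types, and in particular whether every simply connected finite complex occurs rationally. In this paper we show that the answer to the last question is negative, by proving a non-archimedean formality theorem. For every smooth variety $X$ of dimension $n$ over a complete discretely valued field, $X^\an$ is formal. Its cohomology also obeys a constraint that fails for complex projective manifolds: the ring $H^*(X^\an;\QQ)$ embeds in a finite product of copies of $\Lambda^*\QQ^n$.

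The method comes from the work of Chataur and Cirici \cite{CC} on singular complex varieties. They use the first term of the multiplicative weight spectral sequence as a model of the homotopy type. The cocycles on an edge of this term form a subalgebra, and formality follows when this subalgebra computes the cohomology. For a normal crossing variety, the row of weight zero of their model is $\Aa_{pl}(\Delta)$, which need not contain such a subalgebra. A degeneration provides one, through the edge of \emph{highest} weight of its own weight spectral sequence.

The paper is organized as follows. In Section~\ref{Sweight} we realize the cocycles of this edge as piecewise constant forms on $\Delta$, which we call balanced, and show that they are closed under products. In Section~\ref{Spositive} we prove that, for a projective degeneration, the balanced forms are exactly the harmonic cochains. The only input is the Hodge index theorem for divisors, so the characteristic plays no role. The main result, Theorem~\ref{main}, is obtained in Section~\ref{Sformal} by means of alterations. Finally, in Section~\ref{Sdom} we ask which closed manifolds are dominated by some $X^\an$. A simply connected manifold is so dominated if and only if it is dominated by a torus. A non-positively curved manifold is so dominated, or is homotopy equivalent to some $X^\an$, if and only if it is flat. (The two-dimensional case of this last statement was conjectured in \cite{Ca}.) We do not obtain a full list of the homotopy types that occur, and we do not treat non-discrete valuations.

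The closest formality result is due to Petrov and Zavyalov \cite{PZ}. They prove formality of the \'etale and de Rham cohomology algebras of smooth proper rigid spaces over $p$-adic fields that satisfy the weight--monodromy conjecture. In characteristic zero one may hope to extract the formality of $X^\an$ from \cite{DGMS} or \cite{PZ} by splitting off weight zero. Our proof uses neither, and the explicit forms that it produces are responsible for all the other results. The passage from the edge of highest weight to the cohomology of $X^\an$ was studied additively by Liu \cite{Liu}. Our use of the Hodge index theorem is in the tradition of \cite{RZ}, \cite{Ca} and of Garland's method \cite{Ga}. Embeddings of cohomology rings in exterior algebras have appeared in Riemannian geometry, in the study of products of harmonic forms \cite{Kot}, of scalable spaces \cite{BM} and of quasiregular maps \cite{HP}.

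\section{Weight spectral sequence of a degeneration}\label{Sweight}

Throughout the paper, $K$ is a complete discretely valued field, with valuation ring $R$, uniformizer $\varpi$ and residue field $k$. Varieties are separated and of finite type. For a smooth projective variety $Y$ over $k$, we write $N^1(Y)$ for the finite-dimensional $\QQ$-vector space of divisors modulo numerical equivalence. Intersection numbers are degrees over $k$.

\subsection{Dual complexes}

\begin{defi}
A \emph{semistable degeneration} of dimension $n$ is a connected regular scheme $\Xx$, proper and flat over $R$, with the following properties. The generic fibre is smooth of dimension $n$. The special fibre is a reduced divisor $D=\sum_{i\in I}D_i$, and every non-empty intersection of $p+1$ of its irreducible components is smooth over $k$ of dimension $n-p$.
\end{defi}

In this section and the next, $\Xx$ is a semistable degeneration which is projective over $R$. Its \emph{dual complex} $\Delta$ has a $p$-simplex $\sigma$ for each connected component $D_\sigma$ of an intersection of $p+1$ components of $D$. We denote by $V(\sigma)\subset I$ the set of vertices of $\sigma$. We write $\sigma\gtrdot\tau$ when $\tau$ is a face of $\sigma$ of codimension one, and then $j(\sigma,\tau)$ denotes the vertex of $\sigma$ that is not in $\tau$.

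For $j\notin V(\tau)$, the divisor $D_j$ cuts out on $D_\tau$ the disjoint union of the $D_\sigma$ with $\sigma\gtrdot\tau$ and $j(\sigma,\tau)=j$. The divisor $D$ is principal. Hence every curve $C\subset D_\tau$ satisfies
\begin{equation}\label{principal}
\sum_{j\in V(\tau)}D_j\cdot C+\sum_{\sigma\gtrdot\tau}D_\sigma\cdot C=0.
\end{equation}
Here $D_j\cdot C$ is the degree of $\mathcal O_\Xx(D_j)$ on $C$, and $D_\sigma\cdot C$ is computed on $D_\tau$.

\subsection{The row of weight zero}

Over $\CC$, the row of weight zero of the multiplicative weight spectral sequence of $D$ is the Thom--Whitney simple of the algebras of locally constant functions on the strata (see \S2.3 of \cite{CC}). This is the cdga $\Aa_{pl}(\Delta)$ of compatible families of polynomial forms on the simplices of $\Delta$, and it makes sense for every $k$.

We will need coefficients in a local system $\Vv$ of vector spaces on $\Delta$, over $\QQ$ or over $\RR$, possibly of infinite rank. Let $\Vv_\sigma$ be the space of sections over $\sigma$, which we identify with the space of sections over any face of $\sigma$. The polynomial forms with values in $\Vv$ compute $H^*(\Delta;\Vv)$, and the wedge product induces the cup product \cite{Su}.

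Let $e_i$, for $i\in V(\sigma)$, be the standard basis of $\QQ^{V(\sigma)}$. The tangent space $T_\sigma$ of $\sigma$ is spanned by the differences $e_i-e_j$. A \emph{constant $p$-form} $\omega$ is a family of linear maps $\omega_\sigma:\Lambda^pT_\sigma\to\Vv_\sigma$ compatible with restriction to faces. Constant forms are closed, and a product of constant forms is constant. For vertices $i_0,\dots,i_p$ of $\sigma$ we put
$$\omega_\sigma(i_0,\dots,i_p):=\omega_\sigma(e_{i_1}-e_{i_0},\dots,e_{i_p}-e_{i_0}).$$
This is $p!$ times the integral of $\omega$ over the corresponding oriented face.

\begin{lem}\label{constant}
This formula identifies the constant $p$-forms with the simplicial $p$-cocycles. The same holds on each simplex.
\end{lem}
\begin{proof}
Let $E=\QQ^{V(\sigma)}$ and let $\partial$ be contraction with the sum of the coordinates. The complex $(\Lambda^*E,\partial)$ is exact, and it is the augmented chain complex of $\sigma$. We have
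$$\partial(e_{i_0}\wedge\dots\wedge e_{i_p})=(e_{i_1}-e_{i_0})\wedge\dots\wedge(e_{i_p}-e_{i_0}).$$
So $\partial$ identifies $\Lambda^{p+1}E/\partial\Lambda^{p+2}E$ with $\Lambda^pT_\sigma$. This is the statement on $\sigma$, and the identification is compatible with faces.
\end{proof}

\subsection{The edge of highest weight}

\begin{defi}
Let $\omega$ be a constant $p$-form with $p\geq1$, and let $\rho$ be a $(p-1)$-simplex with ordered vertices $i_1,\dots,i_p$. The \emph{Gysin class} of $\omega$ at $\rho$ is
$$\gamma(\omega)_\rho:=\sum_{\kappa\gtrdot\rho}[D_\kappa]\otimes\omega_\kappa(j(\kappa,\rho),i_1,\dots,i_p)\ \in\ N^1(D_\rho)\otimes\Vv_\rho.$$
We call $\omega$ \emph{balanced} if all its Gysin classes vanish. Constant $0$-forms are balanced by convention. The space of balanced $p$-forms is denoted by $\Bb^p(\Vv)$.
\end{defi}

To explain the definition, suppose that $k$ is algebraically closed. In the weight spectral sequence of Rapoport and Zink \cite{RZ}, the terms $E_1^{-p,2p}$ and $E_1^{p,0}$ are both the space of $p$-cochains of $\Delta$, and the $p$-th power of the monodromy operator identifies them. The differential leaving $E_1^{-p,2p}$ is the sum of the coboundary and of the Gysin map (see \S4 of \cite{Liu}). Thus $\Bb^p(\QQ)$ is a rational form of the space $E_2^{-p,2p}$ of cocycles on the edge of highest weight, placed inside the row of weight zero. The proofs below do not depend on this interpretation.

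In Theorem 3.3 of \cite{CC}, the cocycles on the edge form an algebra because they are the kernel of a derivation. We now write down derivations that serve the same purpose here. Let $\tau$ be any simplex, $C\subset D_\tau$ a curve and $o\in V(\tau)$ a vertex. For a constant $p$-form $\omega$, define a constant $(p-1)$-form on $\tau$ by
$$\iota_C\omega:=\sum_{j\in V(\tau)}(D_j\cdot C)\,\iota(e_j-e_o)\omega_\tau+\sum_{\sigma\gtrdot\tau}(D_\sigma\cdot C)\,\big(\iota(e_{j(\sigma,\tau)}-e_o)\omega_\sigma\big)\big|_\tau,$$
where $\iota(v)$ is the interior product with $v$. We extend this definition linearly to $1$-cycles $C$ on $D_\tau$.

\begin{lem}\label{derivation}
The form $\iota_C\omega$ does not depend on $o$. Moreover:
\begin{enumerate}[(1)]
\item For every constant form $\eta$ we have $\iota_C(\omega\wedge\eta)=\iota_C\omega\wedge\eta_\tau+(-1)^p\omega_\tau\wedge\iota_C\eta$.
\item If $\rho$ is a face of $\tau$ with ordered vertices $i_1,\dots,i_p$, then
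$(\iota_C\omega)(i_1,\dots,i_p)=-\gamma(\omega)_\rho\cdot C$.
\end{enumerate}
\end{lem}
\begin{proof}
Replacing $o$ by $o'$ adds to $\iota_C\omega$ the form $\iota(e_o-e_{o'})\omega_\tau$ multiplied by the left-hand side of \eqref{principal}, which is zero. Assertion (1) is the Leibniz rule for interior products, applied to each summand.

For (2), take $o=i_1$. Then $-(\iota_C\omega)(i_1,\dots,i_p)$ equals
\begin{equation}\label{expand}
\sum_{j\in V(\tau)\setminus V(\rho)}(D_j\cdot C)\,\omega_\tau(j,i_1,\dots,i_p)+\sum_{\sigma\gtrdot\tau}(D_\sigma\cdot C)\,\omega_\sigma(j(\sigma,\tau),i_1,\dots,i_p).
\end{equation}
To compute $\gamma(\omega)_\rho\cdot C$, we restrict to $D_\tau\subset D_\rho$ each divisor $D_\kappa$ with $\kappa\gtrdot\rho$. Let $j=j(\kappa,\rho)$.

Suppose that $j\in V(\tau)$. Exactly one connected component of $D_j\cap D_\rho$ contains $D_\tau$, and the others are disjoint from $D_\tau$. So $D_\kappa\cdot C=D_j\cdot C$ if $\kappa$ is a face of $\tau$, and $D_\kappa\cdot C=0$ otherwise. These terms give the first sum in \eqref{expand}.

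Suppose that $j\notin V(\tau)$. Then $D_\kappa$ cuts out on $D_\tau$ the sum of the $D_\sigma$ such that $\sigma\gtrdot\tau$ and $\kappa$ is a face of $\sigma$. Each $\sigma\gtrdot\tau$ arises from exactly one $\kappa$. These terms give the second sum.
\end{proof}

\begin{prop}\label{algebra}
For local systems $\Vv$ and $\Ww$ we have $\Bb^p(\Vv)\wedge\Bb^q(\Ww)\subset\Bb^{p+q}(\Vv\otimes\Ww)$.
\end{prop}
\begin{proof}
If $\omega$ is balanced, then $\iota_C\omega=0$ for all $\tau$ and all $C\subset D_\tau$, by Lemma~\ref{derivation}(2) and Lemma~\ref{constant}. Conversely, if all the $\iota_C\omega$ vanish, then the case $\tau=\rho$ shows that $\gamma(\omega)_\rho$ has degree zero on every curve of $D_\rho$. So $\omega$ is balanced. The result now follows from Lemma~\ref{derivation}(1).
\end{proof}

\section{Positivity implies formality}\label{Spositive}

In this section we show that the algebra of balanced forms computes the cohomology of $\Delta$. We use the Hodge index theorem in the following form, valid over any field (see \S7 of \cite{Kl}). Let $Y$ be a smooth connected projective variety of dimension $m\geq2$ and let $L$ be ample. Then the form $E\cdot E'\cdot L^{m-2}$ is negative definite on the subspace of $N^1(Y)$ defined by $E\cdot L^{m-1}=0$.

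\begin{defi}
A \emph{metric local system} is either the constant system $\QQ$ with its standard inner product, or a local system of real Hilbert spaces with orthogonal monodromy. Its \emph{reduced cohomology} $\ov H^*$ is the quotient of the cocycles by the closure of the coboundaries. For $\QQ$ this is ordinary cohomology.
\end{defi}

Fix an ample line bundle $L$ on $\Xx$, and give each $p$-simplex $\sigma$ the weight $w(\sigma):=D_\sigma\cdot L^{n-p}>0$. For a metric local system $\Vv$, the formula $\sum_\sigma w(\sigma)\langle a(\sigma),b(\sigma)\rangle$ defines an inner product on $p$-cochains. Let $\delta^*$ be the adjoint of the coboundary $\delta$. A cocycle is \emph{harmonic} if it is killed by $\delta^*$. The harmonic cocycles form the orthogonal complement of the coboundaries inside the cocycles, so they map isomorphically onto $\ov H^*(\Delta;\Vv)$.

\begin{teo}\label{harmonic}
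A constant form with values in a metric local system $\Vv$ is balanced if and only if it is harmonic. Hence $\Bb^*(\Vv)\to\ov H^*(\Delta;\Vv)$ is an isomorphism.
\end{teo}
\begin{proof}
Let $\omega$ be a constant $p$-form. We may assume that $1\leq p\leq n$. If $\sigma$ has ordered vertices $i_0,\dots,i_p$ and $\rho_r$ is the face omitting $i_r$, then
\begin{equation}\label{sign}
\omega_\sigma(i_r,i_0,\dots,\widehat{i_r},\dots,i_p)=(-1)^r\omega_\sigma(i_0,\dots,i_p).
\end{equation}
It follows that, for every $(p-1)$-simplex $\rho$ with ordered vertices $i_1,\dots,i_p$,
\begin{equation}\label{adjoint}
w(\rho)\,(\delta^*\omega)(\rho)=\sum_{\sigma\gtrdot\rho}w(\sigma)\,\omega_\sigma(j(\sigma,\rho),i_1,\dots,i_p)=\gamma(\omega)_\rho\cdot L^{n-p}.
\end{equation}
Therefore balanced forms are harmonic.

Assume now that $\omega$ is harmonic, and write $\gamma_\rho=\gamma(\omega)_\rho$. By \eqref{adjoint} we have $\gamma_\rho\cdot L^{n-p}=0$. If $p=n$, then $D_\rho$ is a smooth connected curve, and so $\gamma_\rho=0$. If $p<n$, consider on $N^1(D_\rho)\otimes\Vv_\rho$ the symmetric bilinear form
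$$q_\rho(E\otimes v,E'\otimes v'):=(E\cdot E'\cdot L^{n-p-1})\,\langle v,v'\rangle.$$
Since $\dim D_\rho=n-p+1$, the Hodge index theorem gives $q_\rho(\gamma_\rho,\gamma_\rho)\leq0$, with equality only if $\gamma_\rho=0$. It thus suffices to show that the sum of these numbers over all $\rho$ is zero.

For each $p$-simplex $\sigma$, choose a $1$-cycle $C_\sigma$ on $D_\sigma$ representing $D_\sigma\cdot L^{n-p-1}$. Expand the first argument of $q_\rho$ by the definition of $\gamma_\rho$, and collect the terms belonging to each $\sigma$ by means of \eqref{sign}. This gives
$$\sum_\rho q_\rho(\gamma_\rho,\gamma_\rho)=\sum_\sigma\Big\langle\omega_\sigma(i_0,\dots,i_p),\ \sum_{r=0}^p(-1)^r\,\gamma_{\rho_r}\cdot C_\sigma\Big\rangle.$$
By Lemma~\ref{derivation}(2), the inner sum equals $-\sum_r(-1)^r(\iota_{C_\sigma}\omega)(\rho_r)$. But $\iota_{C_\sigma}\omega$ is a constant $(p-1)$-form on $\sigma$, hence a cocycle on $\sigma$ by Lemma~\ref{constant}. So the inner sum vanishes for every $\sigma$.
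\end{proof}

In terms of the weight spectral sequence, the case $\Vv=\QQ$ says that monodromy maps $E_2^{-p,2p}$ isomorphically onto $E_2^{p,0}$. This is an extreme case of the weight--monodromy conjecture, which in equal characteristic is known in full \cite{Ito}. What matters for us is its combination with Proposition~\ref{algebra}: a product of harmonic forms is harmonic.

\begin{cor}\label{dualformal}
The dual complex $\Delta$ of a projective semistable degeneration of dimension $n$ is formal. The graded ring $H^*(\Delta;\QQ)$ embeds in a finite product of copies of $\Lambda^*\QQ^n$.
\end{cor}
\begin{proof}
By Proposition~\ref{algebra}, $\Bb^*(\QQ)$ is a sub-cdga of $\Aa_{pl}(\Delta)$ with zero differential. By Theorem~\ref{harmonic}, its inclusion is a quasi-isomorphism. By construction it is also a subring of $\prod_\sigma\Lambda^*T_\sigma^*$, and $\dim T_\sigma\leq n$ for all $\sigma$.
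\end{proof}

\begin{example}[Powers of a Tate curve]\label{tate}
Let $E=\mathbb G_m/q^{\ZZ}$ with $q\in K$ and $0<|q|<1$. The map $z\mapsto\log|z|/\log|q|$ induces a homotopy equivalence from $(E^n)^\an$ to the torus $T^n=\RR^n/\ZZ^n$ (see \S6.5 of \cite{Be90}). Here the cohomology ring is the whole of $\Lambda^*\QQ^n$.
\end{example}

\section{Formality of analytifications of smooth varieties}\label{Sformal}

A smooth variety is not known to admit a semistable model, even after extending $K$. In this section we remove this hypothesis, as well as properness and projectivity. We rely on the following results.

\begin{enumerate}[(A)]
\item The analytification of the generic fibre of a semistable degeneration is homotopy equivalent to the dual complex (\S5 of \cite{Be99}).
\item For every integral scheme $\mathcal Y$, projective and flat over $R$, there are a finite extension $K'/K$, a projective semistable degeneration $\Xx'$ over the valuation ring of $K'$, and a surjective generically finite $R$-morphism $\Xx'\to\mathcal Y$ (Theorem 6.5 of \cite{dJ}).
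\item The analytification of a quasi-projective variety is locally contractible (Chapter 14 of \cite{HL}).
\item Let $A\to B$ be a morphism of cdga's over $\QQ$ which has a retraction as a morphism of differential graded $A$-modules. If $B$ is formal, then so is $A$ (Theorem B of \cite{MSZ}).
\end{enumerate}

The next lemma is known to experts, and its proof uses Berkovich's standard homotopy. We include it for completeness.

\begin{lem}\label{open}
Let $X$ be a smooth variety over $K$ and $U\subset X$ a dense open subset. Then $U^\an\to X^\an$ is a weak homotopy equivalence.
\end{lem}
\begin{proof}
Passing to the completion of the perfect closure of $K$ does not change the topological spaces. Over a perfect field, $U$ is obtained from $X$ by successively removing smooth closed subvarieties. So we may assume that $Z=X\setminus U$ is smooth of codimension $c\geq1$. By Theorem 6 of \cite{Mc}, it suffices to show that every point $z$ of $X^\an$ has a basis of open neighbourhoods $B$ such that $B\cap U^\an\to B$ is a weak equivalence. We may assume that $z\in Z^\an$.

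After shrinking $X$, we may suppose that $Z$ is affine and is the preimage of $\Af^{n-c}\times0$ under an \'etale map $X\to\Af^n$. Remove from $X\times_{\Af^n}(Z\times\Af^c)$ the complement of the diagonal in $Z\times_{\Af^{n-c}}Z$. The resulting variety is \'etale over both $X$ and $Z\times\Af^c$, and both maps are isomorphisms over $Z$. An \'etale map is a local isomorphism at a point where it induces an isomorphism of completed residue fields (Theorem 3.4.1 of \cite{Be93}). Hence we may assume that $X=Z\times\Af^c$, with coordinates $t_1,\dots,t_c$ on the second factor.

The point $z$ then has a basis of neighbourhoods $B$ consisting of the points that lie over an open subset of $Z^\an$ and satisfy $|t_i|<r$ for all $i$. For $f\in\mathcal O(Z)[t]$, write $f(t+u)=\sum_\nu f_\nu(t)u^\nu$. For $x\in B$ and $0\leq s\leq r/2$, define a multiplicative seminorm $h(x,s)$ by
$$|f|_{h(x,s)}:=\max_\nu|f_\nu(x)|\,s^{|\nu|}.$$
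The map $h$ is continuous, preserves the projection to $Z^\an$, and satisfies $h(x,0)=x$ and $|t_i|_{h(x,s)}=\max(|t_i(x)|,s)$. So it preserves $B$ and $B\cap U^\an$, and $h(-,r/2)$ is a homotopy inverse of $B\cap U^\an\to B$.
\end{proof}

\begin{prop}\label{compare}
Let $X$ be a smooth connected variety of dimension $n$ over $K$. There is a projective semistable degeneration of dimension $n$ over a finite extension of $K$, with dual complex $\Delta$, and a map $\psi:\Delta\to X^\an$ such that:
\begin{enumerate}[(1)]
\item The map $\psi^*$ is injective on cohomology with coefficients in any local system of finite-dimensional $\QQ$-vector spaces.
\item There are cdga's $A\subset B$, quasi-isomorphic to $\Aa_{pl}(X^\an)$ and $\Aa_{pl}(\Delta)$ respectively, whose inclusion has a retraction of differential graded $A$-modules.
\end{enumerate}
\end{prop}
\begin{proof}
Apply (B) to the closure in $\PP^N_R$ of a dense affine open subset of $X$. Let $X'$ be the generic fibre of $\Xx'$ and $\Delta$ its dual complex. There is a dense affine open $U\subset X$ whose preimage $U'\subset X'$ is finite over $U$. By (A) and Lemma~\ref{open}, there is a weak equivalence $\Delta\to U'^{\,\an}$. Let $\psi$ be its composite with $U'^{\,\an}\to U^\an\to X^\an$. The last of these maps is also a weak equivalence.

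Let $F\subset F'$ be the function fields of $U$ and $U'$, and let $F''$ be a finite normal extension of $F$ containing $F'$. Put $G=\mathrm{Aut}(F''/F)$ and $H=\mathrm{Aut}(F''/F')$. Let $Y$ be the analytification of the normalization of $U$ in $F''$. The varieties $U$ and $U'$ are normal. By the conjugacy theorems for prime ideals and for absolute values in normal extensions, the fibres of $Y\to U^\an$ are the $G$-orbits and those of $Y\to U'^{\,\an}$ are the $H$-orbits. These maps are proper and surjective, so
$$U^\an=Y/G\quad\text{and}\quad U'^{\,\an}=Y/H.$$

All three spaces are paracompact, and they are locally contractible by (C). Their singular cohomology is therefore sheaf cohomology. For a local system $\Vv$ as in (1), pull-back then identifies $H^*(Y/G;\Vv)$ with $H^*(Y;\Vv)^G$, and similarly for $H$. In particular, pull-back from $U^\an$ to $Y$ is injective. It factors through $U'^{\,\an}$, which proves (1).

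Let $A=\Aa_{pl}(Y)^G$ and $B=\Aa_{pl}(Y)^H$. By the same identification, the maps $\Aa_{pl}(U^\an)\to A$ and $\Aa_{pl}(U'^{\,\an})\to B$ are quasi-isomorphisms. Averaging over $G$ is the retraction required in (2).
\end{proof}

\begin{teo}\label{main}
Let $X$ be a smooth connected variety of dimension $n$ over a complete discretely valued field. Then $X^\an$ is a formal topological space, and the graded ring $H^*(X^\an;\QQ)$ embeds in a finite product of copies of $\Lambda^*\QQ^n$. The same holds for the dual complex of every semistable degeneration of dimension $n$, projective or not.
\end{teo}
\begin{proof}
Take $\Delta$ as in Proposition~\ref{compare}. By Corollary~\ref{dualformal}, the cdga $B$ of that proposition is formal. Hence $A$ is formal by (D), and so is $X^\an$. The embedding is the composite of $\psi^*$ with the embedding of Corollary~\ref{dualformal}. The last assertion follows from (A).
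\end{proof}

\begin{example}[Massey products]
Let $a$ and $b$ be the two inclusions of $S^2$ in $S^2\vee S^2$. Attach a $5$-cell along the Whitehead product $[a,[a,b]]$. The resulting simply connected complex has a non-trivial triple Massey product. It is the dual complex of a normal crossing variety, up to homotopy \cite{Kol}. By Theorem~\ref{main}, it does not have the rational homotopy type of the dual complex of any semistable degeneration, in any dimension or characteristic.
\end{example}

\begin{example}[Fundamental groups]
The fundamental group of a formal space is $1$-formal. Hence neither the integral Heisenberg group of rank three nor the group of the Borromean rings is the fundamental group of $X^\an$ for a smooth variety $X$.
\end{example}

\section{Domination of manifolds}\label{Sdom}

In this section $M$ is a closed connected smooth manifold of dimension $d$, with fundamental group $\pi$ and rational orientation system $\ori$. We first treat simply connected manifolds, using Theorem~\ref{main}. We then use balanced forms with Hilbert coefficients to treat manifolds with large fundamental group.

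\begin{defi}
A space $Y$ \emph{dominates} $M$ if there is a map $\varphi:Y\to M$ such that $\varphi^*$ is non-zero on $H^d(M;\ori)$. We say that $M$ is \emph{analytically dominated} if it is dominated by $X^\an$ for some smooth connected variety $X$ over $K$, of any dimension.
\end{defi}

In particular, a manifold that is homotopy equivalent to the dual complex of a semistable degeneration is analytically dominated.

\begin{teo}\label{simply}
If $M$ is simply connected, the following conditions are equivalent.
\begin{enumerate}[(a)]
\item $M$ is analytically dominated.
\item $M$ is formal and the graded ring $H^*(M;\QQ)$ embeds in $\Lambda^*\QQ^d$.
\item There is a map $T^d\to M$ of non-zero degree.
\end{enumerate}
The implication from (a) to (b) holds for every orientable $M$.
\end{teo}
\begin{proof}
Assume (a), with $M$ orientable. An orientable closed manifold dominated by a formal space is formal (Theorem A of \cite{MSZ}), so $M$ is formal by Theorem~\ref{main}. The same theorem gives a morphism of graded rings $H^*(M;\QQ)\to\Lambda^*\QQ^n$ which is non-zero on the top class. Compose it with a coordinate projection $\Lambda^*\QQ^n\to\Lambda^*\QQ^d$ under which this class survives. By Poincar\'e duality every non-zero ideal of $H^*(M;\QQ)$ contains the top class, so the composite is injective. This proves (b).

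Assume (b). Since $M$ is formal and $\Lambda^*\QQ^d$ is a model of $T^d$, the embedding is induced by a map $g$ from $T^d$ to the rationalization $M_\QQ$ \cite{Su}. The homotopy fibre of $M\to M_\QQ$ is connected and has torsion abelian homotopy groups. So the successive obstructions to lifting $g$ along the Moore--Postnikov tower lie in torsion groups $H^j(T^d;P)$, with constant coefficients $P$ and $2\leq j\leq d$. Multiplication by an integer $m$ on $T^d$ acts on such a group as $m^j$. Each obstruction therefore vanishes after precomposition with a suitable multiplication. After finitely many steps we obtain a map $T^d\to M$ of non-zero degree, which proves (c).

Finally, (c) implies (a) by Example~\ref{tate}.
\end{proof}

\begin{example}[Four-manifolds]
Simply connected closed $4$-manifolds are formal. The wedge product on $\Lambda^2\QQ^4$ is the diagonal form $\langle2,2,2,-2,-2,-2\rangle$. A unimodular form with $b_2^+\leq3$ and $b_2^-\leq3$ is rationally diagonal with entries $\pm1$. Hence such a manifold is analytically dominated if and only if $b_2^+\leq3$ and $b_2^-\leq3$. For instance, no semistable degeneration has a dual complex homotopy equivalent to a K3 surface, or to the connected sum of four copies of $\CC\PP^2$.
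\end{example}

An orthogonal representation $V$ of $\pi$ on a real Hilbert space is \emph{weakly mixing} if the Hilbert tensor product $V\hot V$ has no non-zero invariant vector. On finite complexes, induced maps, homotopies, cup products and Poincar\'e duality are given at the cochain level by finite formulas over the group ring. They are thus continuous for Hilbert coefficients, and pass to reduced cohomology.

\begin{prop}\label{mixing}
If $M$ is analytically dominated, then $\ov H^*(M;V)=0$ for every weakly mixing representation $V$ of $\pi$.
\end{prop}
\begin{proof}
By Proposition~\ref{compare}(1), the dual complex $\Delta$ of a projective semistable degeneration dominates $M$, through a map $\varphi$. Suppose that $x\in\ov H^p(M;V)$ is non-zero. By Poincar\'e duality there is a class $y\in\ov H^{d-p}(M;V\otimes\ori)$ such that the product $\langle x\cup y\rangle\in H^d(M;\RR\otimes\ori)$, formed with the inner product of $V$, is non-zero. On the other hand, $\ov H^d(M;(V\hot V)\otimes\ori)$ is isomorphic to $\ov H_0(M;V\hot V)$. This is the space of invariant vectors of $V\hot V$, which is zero. So the product $x\cup y$ with coefficients in $(V\hot V)\otimes\ori$ vanishes.

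By Theorem~\ref{harmonic}, the classes $\varphi^*x$ and $\varphi^*y$ are represented by balanced forms $\omega$ and $\eta$. By Proposition~\ref{algebra}, the form $\omega\wedge\eta$ is balanced. With coefficients in the Hilbert tensor product, its reduced class is $\varphi^*(x\cup y)=0$. Theorem~\ref{harmonic} then shows that the form $\omega\wedge\eta$ is itself zero.

The values of this form lie in the algebraic tensor product, which injects in the Hilbert tensor product. We may therefore apply the inner product to them, and we obtain $\langle\omega\wedge\eta\rangle=0$. But this form represents $\varphi^*\langle x\cup y\rangle$, which is non-zero. This is a contradiction.
\end{proof}

We say that \emph{zero is in the spectrum} of $M$ if, for some $p$, the combinatorial Laplacian on the cochains $C^p(M;\ell^2\pi)$ of a triangulation is not invertible. This holds if $M$ has non-positive sectional curvature. It also holds if $M$ is aspherical and $\pi$ satisfies the strong Novikov conjecture (see \cite{Lo} and Chapter 12 of \cite{Lu}). The limiting argument in the next proof follows an idea of Shalom \cite{Sh}.

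\begin{teo}\label{amenable}
If $M$ is analytically dominated and zero is in the spectrum of $M$, then $\pi$ is amenable.
\end{teo}
\begin{proof}
There are unit cochains $c_m\in C^p(M;\ell^2\pi)$ such that $\delta c_m$ and $\delta^*c_m$ tend to zero. Let $V$ be the ultrapower of $\ell^2\pi$ along a non-principal ultrafilter. The triangulation is finite, so the sequence $(c_m)$ defines a harmonic unit cochain in $C^p(M;V)$. Hence $\ov H^p(M;V)\neq0$. By Proposition~\ref{mixing}, the representation $V\hot V$ has a non-zero invariant vector.

The formula $(a_m)\otimes(b_m)\mapsto(a_m\otimes b_m)$ embeds $V\hot V$ isometrically and equivariantly in the ultrapower of $\ell^2\pi\hot\ell^2\pi$. So $\ell^2\pi\hot\ell^2\pi$ has almost invariant vectors. This representation is a multiple of the regular one, and therefore $\pi$ is amenable.
\end{proof}

\begin{teo}\label{flat}
If $M$ is a Riemannian manifold of non-positive sectional curvature, the following conditions are equivalent.
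\begin{enumerate}[(a)]
\item $M$ is homotopy equivalent to $X^\an$ for a smooth projective variety $X$ over $K$.
\item $M$ is analytically dominated.
\item $M$ is flat.
\end{enumerate}
\end{teo}
\begin{proof}
Clearly (a) implies (b). If (b) holds, then $\pi$ is amenable by Theorem~\ref{amenable}. A closed manifold of non-positive curvature with amenable fundamental group is flat (see \cite{AB}), which gives (c).

Assume (c). By Bieberbach's theorem, $M=T^d/G$ for a finite group $G$ acting freely by affine maps $x\mapsto A_gx+b_g$, with $A_g\in GL_d(\ZZ)$. Let $m=|G|$. Since $m$ annihilates $H^1(G;T^d)$, we may move the origin so that $mb_g\in\ZZ^d$ for all $g$. Let $E=\mathbb G_m/\varpi^{m\ZZ}$. In multi-index notation, the formula
$$g\cdot z=\varpi^{mb_g}z^{A_g}$$
defines an action of $G$ on $E^d$. The homotopy equivalence $(E^d)^\an\to T^d$ of Example~\ref{tate} is equivariant. Hence $G$ acts freely on $(E^d)^\an$, and so on $E^d$. The quotient $X=E^d/G$ is smooth and projective, and $X^\an=(E^d)^\an/G$ is homotopy equivalent to $T^d/G=M$.
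\end{proof}

\begin{example}[Locally symmetric spaces]
No closed locally symmetric manifold of non-compact type is homotopy equivalent to the dual complex of a semistable degeneration. This includes hyperbolic rational homology spheres, which are formal and satisfy the restriction of Theorem~\ref{main} on the cohomology ring.
\end{example}

\begin{thebibliography}{DGMS75}

\bibitem[AB98]{AB} S. Adams and W. Ballmann, \emph{Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998).

\bibitem[BM22]{BM} A. Berdnikov and F. Manin, \emph{Scalable spaces}, Invent. Math. 229 (2022).

\bibitem[Ber90]{Be90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Ber93]{Be93} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[Ber99]{Be99} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).

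\bibitem[Car16]{Ca} D. Cartwright, \emph{Excluded homeomorphism types for dual complexes of surfaces}, in Nonarchimedean and tropical geometry, Springer, 2016; arXiv:1506.04712.

\bibitem[CC17]{CC} D. Chataur and J. Cirici, \emph{Rational homotopy of complex projective varieties with normal isolated singularities}, Forum Math. 29 (2017).

\bibitem[dJ96]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[DGMS75]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem[Gar73]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[HP25]{HP} S. Heikkil\"a and P. Pankka, \emph{De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean}, Ann. of Math. 201 (2025).

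\bibitem[HL16]{HL} E. Hrushovski and F. Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Studies 192, 2016.

\bibitem[Ito05]{Ito} T. Ito, \emph{Weight-monodromy conjecture over equal characteristic local fields}, Amer. J. Math. 127 (2005).

\bibitem[KK14]{KK} M. Kapovich and J. Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Kle71]{Kl} S. Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, 1971.

\bibitem[Kol14]{Kol} J. Koll\'ar, \emph{Simple normal crossing varieties with prescribed dual complex}, Algebr. Geom. 1 (2014).

\bibitem[Kot01]{Kot} D. Kotschick, \emph{On products of harmonic forms}, Duke Math. J. 107 (2001).

\bibitem[Liu19]{Liu} Y. Liu, \emph{Monodromy map for tropical Dolbeault cohomology}, Algebr. Geom. 6 (2019); arXiv:1704.06949.

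\bibitem[Lot96]{Lo} J. Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. 42 (1996).

\bibitem[L\"uc02]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[McC66]{Mc} M. McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).

\bibitem[MSZ23]{MSZ} A. Milivojevi\'c, J. Stelzig and L. Zoller, \emph{Formality is preserved under domination}, arXiv:2306.12364.

\bibitem[PZ26]{PZ} A. Petrov and B. Zavyalov, \emph{Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture}, arXiv:2607.14517.

\bibitem[RZ82]{RZ} M. Rapoport and T. Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982).

\bibitem[Sha00]{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

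\bibitem[Sul77]{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\end{thebibliography}

\end{document}
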